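# Global asymptotic stability of all totally nonnegative KP solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every KP-II multi-line soliton given by a point of the totally nonnegative Grassmannian is stable and asymptotically stable, up to a slow modulation of its phases, under every perturbation in $L^2(\mathbb R^2)$. No smallness, weight or regularity is assumed. As $t\to\pm\infty$ the solution resolves into a modulated soliton web and one radiation field in each face of the web.

## 1. Introduction

We write the KP-II equation as
$$4u_t=u_{xxx}+6uu_x+3q_y,\qquad q_x=u_y. \tag{1}$$
Fix $\kappa_1<\dots<\kappa_n$ and $0<k<n$, and put $\theta_j=\kappa_jx+\kappa_j^2y+\kappa_j^3t$. For $J\subset[n]$, let $\kappa_J$ and $\theta_J$ be the sums over $j\in J$, and let $K_J=\prod_{i<j\text{ in }J}(\kappa_j-\kappa_i)$. A point $A\in \mathrm{Gr}_{\ge0}(k,n)$, with Plücker coordinates $\Delta_J(A)\geq 0$, gives the soliton
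$$u_A=2\partial_x^2\log\tau_A,\qquad \tau_A=\sum_{|J|=k}\Delta_J(A)K_Je^{\theta_J}.$$
Kodama and Williams described the webs formed by these solutions [KW1, KW2] and identified total nonnegativity as the condition for regularity [KW3]. The webs model patterns seen in shallow water, so it is a basic question whether they are stable.

**Previous results.**

* For one line soliton, Mizumachi and Tzvetkov proved stability on $\mathbb R\times\mathbb T$ [MT]. On $\mathbb R^2$, Mizumachi proved modulational and asymptotic stability for small perturbations with weights or low-frequency conditions. He also showed that modulation is necessary [M1, M2].
* Pompili proved codimension-one stability of the line soliton in a weighted space by a Bäcklund transform. He lists modulational $L^2$ stability and asymptotic stability of multisolitons as open [P].
* Mizumachi proved linear stability of elastic 2-line solitons [M3] and spectral stability of Y-solitons [M4].
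* For totally positive $A$, Wu obtained a uniform $L^\infty$ bound for perturbations that are small, with eight derivatives, in weighted $L^1\cap L^\infty$ [W].
* Without solitons, Chen proved scattering for large localized data and showed that scattering fails for some $L^2$ data [Ch]. Local decay and rigidity results are in [MMPP, dBM].

**Results.** For $B\in\mathrm{Gr}_{\ge0}(k,n)$ and functions $\alpha=(\alpha_J)_{J\subset[n]}$, define
$$p_J^\alpha=\frac{\Delta_J(B)K_Je^{\theta_J+\alpha_J}}{\sum_I\Delta_I(B)K_Ie^{\theta_I+\alpha_I}},\qquad u_B^\alpha=\sum_{I,J}(\kappa_I-\kappa_J)^2p^\alpha_Ip^\alpha_J,$$
where $I,J$ are $k$-subsets. Write $\alpha_j=\alpha_{\{j\}}$. If the $\alpha_j$ are constant and $\alpha_J=\sum_{j\in J}\alpha_j$, then $u_B^\alpha$ is the exact soliton of $B\,\mathrm{diag}(e^{\alpha_j})$. The function $p_J^\alpha$ is a smoothed indicator of the face of the web labelled $J$.

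All functions are real, and $\|\cdot\|$ is the $L^2(\mathbb R^2)$ norm.

**Theorem 1.** *Fix $N_0,\delta>0$. There is $C=C(\kappa,N_0,\delta)$ with the following property. Let $A\in\mathrm{Gr}_{\ge0}(k,n)$ and $N=\|w_0\|\le N_0$. Then (1) has a global solution $u\in u_A+C(\mathbb R;L^2)$ with $u(0)=u_A(0)+w_0$, unique in the class of Proposition 4. There exist $B\in \mathrm{Gr}_{\ge0}(k,n)$, Lipschitz functions $\alpha_J(x,y,t)$, and $L^2$ solutions $v_J$ of KP-II with $\|v_J\|\le N$, such that:*

*(a) (Slow modulation) $|\nabla_{x,y,t}\alpha_J|\le\min(\delta,CN)$, and $|\alpha_J-\sum_{j\in J}\alpha_j|+|\alpha_J(0,0,0)|\le CN$.*

*(b) (Stability) $\sup_t\|u-u_B^\alpha\|\le CN$.*

*(c) (Resolution) $\|u-u_B^\alpha-\sum_Jp_J^\alpha v_J\|\to0$ as $t\to\pm\infty$.*

*(d) (Asymptotic stability) For every $J$, as $t\to\pm\infty$,*
$$\iint u_B^\alpha\Big(|u-u_B^\alpha|^2+|\nabla_{x,y}\alpha_J|^6+\big|\alpha_J-\sum_{j\in J}\alpha_j\big|^6\Big)\,dx\,dy\to0 .$$

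*(e) If no three $\kappa_j$ are in arithmetic progression, one can take $\alpha_J=\sum_{j\in J}\alpha_j$.*

*(f) Suppose that $A$ is irreducible in the sense of [KW1], and that distinct sets $J$ of equal size have distinct sums $\kappa_J$. Then $B$ lies in the positroid cell of $A$, and $\operatorname{dist}(A,B)\le C_AN$.*

By (d), the radiation leaves the web, and along the web $u$ becomes locally an exact soliton. No rate of convergence is claimed. The proof uses a second new result.

**Theorem 2.** *For every $L^2$ solution $v$ of KP-II, every $r\in\mathbb R$ and every $c>3r^2/4$,*
$$\iint_{x+ry+ct<0}v(t)^2\,dx\,dy\to0\quad\text{as }t\to+\infty .$$

The use of Miura and Bäcklund maps for stability goes back to [MV, MT, P]. The Miura energy identity for KP-II is used in [KM], and mass monotonicity comes from [MM, dBM]. The main new step is Proposition 10: classical total positivity removes all the solitons at once, for a perturbation of any size, and leaves a remainder of norm at most $\|w_0\|$.

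We write $Sj=S\cup\{j\}$, $z=(x,y)$ and $\chi(s)=(1+e^s)^{-1}$. Wronskians are taken in $x$.

## 2. Preliminaries

### 2.1 Classical facts

Put
$$H_V=\partial_y-\partial_x^2-V,\quad H_V^*=-\partial_y-\partial_x^2-V,\quad P_{V,q}=\partial_x^3+\tfrac32V\partial_x+\tfrac34(V_x+q).$$
The pair $(V,q)$ solves (1) exactly when $H_V$ commutes with $\partial_t-P_{V,q}$.

**Darboux transformations** [MS]. Let $f_1,\dots,f_d$ solve $H_Vf=0$, with $W=\mathrm{Wr}(f)$ nowhere zero. Put $V'=V+2\partial_x^2\log|W|$ and $Db=\mathrm{Wr}(f,b)/W$.

* We have $H_{V'}D=DH_V$ and $\mathrm{Wr}(f,b_1,\dots,b_l)=W\,\mathrm{Wr}(Db_1,\dots,Db_l)$.
* Suppose also that $(V,q)$ solves (1) and $\partial_tf_i=P_{V,q}f_i$. Put $q'=q+2\partial_x\partial_y\log|W|$. Then $D$ intertwines $\partial_t-P_{V,q}$ with $\partial_t-P_{V',q'}$, and $(V',q')$ solves (1).
* The *duals* $f_i^*=(-1)^{d-i}\mathrm{Wr}(f_j:j\ne i)/W$ solve $H_{V'}^*f^*=0$. They satisfy $\mathrm{Wr}(f_i^*:i\in I)=\pm\mathrm{Wr}(f_i:i\notin I)/W$, with signs independent of $f$.

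The statements about $H$ also hold with $H$ and $H^*$ exchanged.

**Chebyshev systems.** Call $(f_1,\dots,f_d)$ a *Chebyshev system* if $\mathrm{Wr}(f_1,\dots,f_l)$ never vanishes for $1\le l\le d$. By Rolle's theorem, a nonzero linear combination then has at most $d-1$ zeros on each horizontal line.

**The Gantmacher–Krein theorem** (see [Ka]). A $k$-plane in $\mathbb R^n$ is totally nonnegative if and only if each of its vectors has at most $k-1$ sign changes, ignoring zeros.

### 2.2 An exchange lemma

An *edge* of $B$ is a pair $e=(Si,Sj)$ with $i<j$ and $\Delta_{Si}(B)\Delta_{Sj}(B)>0$. Put $[G]_e=G_{Sj}-G_{Si}$ and
$$\zeta_e=[\log p^\alpha]_e=\theta_j-\theta_i+[\alpha]_e+\text{const}.$$
Note that
$$\theta_j-\theta_i=(\kappa_j-\kappa_i)(x+ry+ct),\quad r=\kappa_i+\kappa_j,\quad c=\tfrac34r^2+\tfrac14(\kappa_j-\kappa_i)^2. \tag{2}$$

**Lemma 3.** *Suppose $|\alpha_J-\sum_{j\in J}\alpha_j|\le C_0$. Then for all numbers $G_J$,*
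$$p_I^\alpha p_J^\alpha|G_I-G_J|\le C(\kappa,C_0)\sum_ee^{-|\zeta_e|}\,|[G]_e| .$$
*In particular, $\sum_{I\ne J}p_I^\alpha p_J^\alpha$ and $u_B^\alpha$ are $O(\sum_ee^{-|\zeta_e|})$.*

*Proof.* Assume $p_Ip_J>0$ and take $i\in I\setminus J$. The Plücker relation gives
$$p_Ip_J\lesssim\max_{j\in J\setminus I}p_{I-i+j}\,p_{J-j+i}.$$
One of the two sets in the maximizing pair has weight $\gtrsim\min(p_I,p_J)$. It is adjacent to one of $I,J$ and one step closer to the other. By induction, $I$ and $J$ are joined by a path of edges on which all weights are $\gtrsim\min(p_I,p_J)$. The smaller weight on an edge $e$ is at most $e^{-|\zeta_e|}$. Sum along the path. ∎

### 2.3 The Cauchy problem

For $u=u_A+w$, equation (1) means
$$4w_t=w_{xxx}+3\partial_x^{-1}w_{yy}+3(w^2+2u_Aw)_x. \tag{3}$$
Let $\mathcal U(t)$ be the linear group, with symbol $e^{it\Omega}$ and $4\Omega=-\xi^3+3\eta^2/\xi$.

We quote the standard bilinear estimate for KP-II [Bo, TT; MST, §4]. There are $\nu>0$, $\frac12<b<b'<1$, and a space $X$ with norm $\|\mathsf m\hat w\|_{L^2(\mathbb R^3)}$, where $\langle\tau-\Omega\rangle^b\lesssim \mathsf m\lesssim\langle\tau-\Omega\rangle^{b'}$. Its restriction $X_T$ to $|t|\le T\le1$ satisfies
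$$\Big\|\int_0^t\mathcal U(t-t')\partial_x(w_1w_2)\,dt'\Big\|_{X_T}\lesssim T^\nu\|w_1\|_{X_T}\|w_2\|_{X_T}.$$

**Proposition 4.** *For $w_0\in L^2$, equation (3) has a global solution in $C(\mathbb R;L^2)$. It is unique among solutions lying in $X$ locally in time, and it depends continuously on $w_0$. If $w_0$ and $\partial_x^{-1}\partial_yw_0$ lie in $H^\infty$, then $w$ and $\partial_x^{-1}w_y$ lie in $C(\mathbb R;H^\infty)$.*

*Proof.* We follow the treatment of one line soliton in [MST]. If $c\ge3r^2/4$, then
$$\partial_\xi\big(\Omega(\xi,\eta+r\xi)-c\xi\big)\le-\tfrac34\xi^2 .$$
By Plancherel's theorem, the $L^2$ norm of $\partial_x\mathcal U(t)w_0$ on any plane $x+ry+ct=\text{const}$ is $\lesssim\|w_0\|$. This bound transfers to $X$, because $b>\frac12$.

By Lemma 3, $u_A$ and its derivatives are $O(\sum_ee^{-|\zeta_e|})$, with $\alpha=0$. So (2) gives $\|\partial_x(u_Aw)\|_{L^2(|t|\le T)}\lesssim\|w\|_{X_T}$. The Duhamel operator maps $L^2$ to $X_T$ with norm $O(T^{1-b'})$.

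The contraction principle now gives local well-posedness, on a time interval controlled by $\|w_0\|$. Differentiating the equation gives persistence of regularity. The identity $\frac d{dt}\|w\|^2=\frac32\iint (u_A)_xw^2$ makes the solution global. The last assertion follows by applying $\partial_x^{-1}\partial_y$ to Duhamel's formula. ∎

An *$L^2$ solution* is such a solution with $u_A$ replaced by $0$. A *smooth solution* is a solution of (1) with $v,q\in C(\mathbb R;H^\infty)$. By the energy estimate for differences, it is the $L^2$ solution with the same datum.

### 2.4 The forced Burgers equation

**Lemma 5.** *Let $a\in L^\infty_yL^2_x$ and $a_x,h\in L^2(\mathbb R^2)$ satisfy $a_y=(2\lambda a+a^2+h)_x$, with $\lambda\in\mathbb R$. Put $N^2=\|a_x\|^2+\|h\|^2$.*

*(i) $\int a^2dx\to0$ as $y\to\pm\infty$. Moreover $\iint a_xh=0$, $\sup_y\int a^2dx\le N^2$ and $\|a\|_{L^6}\le N$.*

*(ii) Let $\zeta$ be $C^1$, with $\zeta_x\ge c_0>0$ and $|\nabla\zeta|\le 1/c_0$. For either sign,*
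$$\iint\chi(\pm\zeta)a^6\le4N^4\iint\chi(\pm\zeta)a_x^2. \tag{4}$$
*If also $|\zeta_y-2\lambda\zeta_x|\ge c_0$, then*
$$\iint e^{-|\zeta|}a^2\le C(c_0)(1+N^4)\iint\chi(\pm\zeta)(a_x^2+h^2). \tag{5}$$

*Proof.* Locally in $y$ we have $a\in L^2_yH^1_x$ and $a_y\in L^2_yH^{-1}_x$, so the chain rule applies. For smooth $\eta$ with $\eta(0)=\eta'(0)=0$ and $\eta''$ bounded,
$$\partial_y\int\eta(a)\,dx=-\int\eta''(a)a_xh\,dx .$$
In particular, $\int a^2dx$ has limits $\ell_\pm$ at $y=\pm\infty$.

Take $\eta\in C_c^\infty$ with $0\le\eta(s)\le s^2$ and $\eta(s)=s^2$ on $[-1,1]$. Put $\eta_\epsilon(s)=\epsilon^2\eta(s/\epsilon)$. Since $\|a\|_{L^\infty_x}^2\le\|a\|_{L^2_x}\|a_x\|_{L^2_x}$, we have $\|a\|_{L_x^\infty}\to0$ along some sequence $y\to+\infty$. Hence
$$\ell_+\le\int\eta_\epsilon(a(x,y_0))\,dx+C\iint_{y>y_0}|a_xh| .$$
Let $\epsilon\to0$ and then $y_0\to\infty$. This gives $\ell_+=0$, and similarly $\ell_-=0$. Thus $\int a^2dx=-2\iint_{y'<y}a_xh$, and (i) follows.

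On a half-line in $x$ we have $\int a^6\le4N^4\int a_x^2$. For fixed $y$, the weight $\chi(\pm\zeta)$ is an average of indicators of half-lines. This proves (4).

For (5), use
$$(a^2)_y=\big(2\lambda a^2+\tfrac43a^3+2ah\big)_x-2a_xh. \tag{6}$$
Multiply by $\chi(\pm\zeta)$ and integrate over $|y|<Y$. By (i), as $Y\to\infty$,
$$\iint_{|y|<Y}|\chi'(\zeta)|a^2\lesssim\iint_{|y|<Y}\Big(|\chi'(\zeta)|(|a|^3+|ah|)+\chi(\pm\zeta)|a_xh|\Big)+o(1).$$
Now use $|a|^3+|ah|\le\epsilon a^2+C_\epsilon(a^6+h^2)$, the bounds $e^{-|\zeta|}/4\le|\chi'(\zeta)|\le\chi(\pm\zeta)$, and (4). ∎

## 3. Frames

Let $\mathcal B$ be the class of smooth functions $m(x,y)$ that are bounded with all derivatives, have $\nabla m\in L^4\cap L^\infty_yL^2_x$, and have all derivatives of order at least two in $L^2$. It contains $H^\infty$. It is closed under differentiation, under products, and under composition with functions smooth near the closure of the range. All derivatives of positive order tend to zero at infinity.

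We use the following property of the heat kernel.

**(H)** Let $m$ be the bounded solution of $m_y=m_{xx}+2\lambda m_x$ on $y\ge L$, with $m_x(\cdot,L)$ Schwartz. Then $\|\partial_x^lm\|_{L^p_x}\lesssim\langle y-L\rangle^{-l/2+1/(2p)}$ for $l\ge1$, so $m\in\mathcal B$ on this half-plane. If $m(\cdot,L)$ has positive limits at both ends, then $m\ge c>0$ for all large $y$.

A *frame* for $v\in H^\infty$ is a tuple $\psi_j=e^{\theta_j}m_j$, $j\in[n]$, with
$$H_v\psi_j=0,\qquad m_j\in\mathcal B,\qquad \liminf_{|z|\to\infty}m_j>0 .$$
Put $W_J=\mathrm{Wr}(\psi_j:j\in J)$, with indices in increasing order.

The next notion is the weak version of a frame, which survives limits. A *lattice of size $N$* consists of $v\in L^2$ and continuous functions $\Phi_J$ on $\mathbb R^2$, for $J\subset[n]$, with $\Phi_\emptyset=0$ and the following properties.

* **(L1)** $v_J:=v+2\partial_x^2\Phi_J$ satisfies $\|v_J\|\le N$.
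* **(L2)** For $j\notin S$, the *increment* $\phi=\Phi_{Sj}-\Phi_S$ satisfies $\|\phi_x\|_{L^\infty_yL^2_x}\le N$ and $\phi_y=\phi_{xx}+2\kappa_j\phi_x+\phi_x^2+v_S$.
* **(L3)** For $i<j$ outside $S$, the function $E=\Phi_{Sij}+\Phi_S-\Phi_{Si}-\Phi_{Sj}$ satisfies $(\kappa_j-\kappa_i)(e^E-1)=\partial_x(\Phi_{Sj}-\Phi_{Si})$.

We call $j$ the *type* of the increment. Lemma 5 applies to each increment, with $\lambda=\kappa_j$ and
$$a=\phi_x,\quad a_x=\tfrac12(v_{Sj}-v_S),\quad h=\tfrac12(v_{Sj}+v_S),\quad \phi_y=2\kappa_ja+a^2+h. \tag{7}$$

**Lemma 6.** *For a frame, $W_J=K_Je^{\theta_J+\Phi_J}$ with $\Phi_J\in\mathcal B$, and $(v,\Phi)$ is a lattice of size $\|v\|$.*

*Proof.* The function $M_J=e^{-\theta_J}W_J/K_J$ lies in $\mathcal B$, and $M_J-\prod_{j\in J}m_j\to0$ at infinity. Suppose $\inf M_S>0$. By the Darboux transformation, $m=M_{Sj}/M_S$ solves $m_y=m_{xx}+2\kappa_jm_x+v_Sm$. It has a positive lower bound outside a compact set, so $\inf m>0$ by the maximum principle. By induction, $\Phi_J=\log M_J\in\mathcal B$, and the equation in (L2) holds.

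Lemma 5(i) gives $\|v_S\|^2=\|v_{Sj}\|^2=\|a_x\|^2+\|h\|^2$, and hence the bounds in (L1) and (L2). Property (L3) is Jacobi's identity $\mathrm{Wr}(W_{Si},W_{Sj})=W_SW_{Sij}$. ∎

**Lemma 7.** *Let $(v,q)$ be a smooth solution. A frame for $v(0)$ extends to frames for $v(t)$, $t\in\mathbb R$, satisfying $\partial_t\psi_j=P_{v,q}\psi_j$.*

*Proof.* Drop the index $j$. We solve $(\partial_t-P_{v,q}-3\kappa H_v)\psi=0$, that is,
$$m_t=m_{xxx}+3\kappa m_y-3\kappa^2m_x+\tfrac32v(m_x-\kappa m)+\tfrac34(v_x+q)m. \tag{8}$$
By the usual energy estimates, this linear equation is well posed in every $H^s$, in both time directions.

The function $m^0=m(x+3\kappa^2t,y,0)$ solves (8) up to an error in $C(\mathbb R;H^\infty)$, because $m^0_y-2\kappa m^0_x\in H^\infty$. So there is a solution $m\in m^0+C(\mathbb R;H^\infty)$ with the given datum. It lies in $\mathcal B$ and has positive lower limit at infinity.

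Since $H_v$ commutes with $\partial_t-P_{v,q}-3\kappa H_v$, the function $e^{-\theta}H_v\psi\in C(\mathbb R;H^\infty)$ solves (8) with zero datum. It therefore vanishes. ∎

**Lemma 8.** *Let $u=u_A+w$ solve (3) with $w_0\in\partial_xC_c^\infty$, let $v,\psi$ be as in Lemma 7, and let $B\in\mathrm{Gr}_{\ge0}(k,n)$. If*
$$u=v+2\partial_x^2\log\tau,\qquad\tau=\sum_J\Delta_J(B)K_Je^{\theta_J+\Phi_J}, \tag{9}$$
*holds at $t=0$, then it holds for all $t$.*

*Proof.* Let $\tilde u$ be the right side of (9), and put $\tilde q=q+2\partial_x\partial_y\log\tau$. Since $\tau=\mathrm{Wr}(B\psi)>0$, the pair $(\tilde u,\tilde q)$ solves (1). So does $(u,q_u)$, where $q_u=2\partial_x\partial_y\log\tau_A+\partial_x^{-1}w_y$.

Work on a compact time interval. All four functions are bounded together with their spatial derivatives. They are also bounded in $L^\infty_yL^2_x$. Indeed, a second derivative of $\log\tau$ is $O(\sum_J|\nabla^2\Phi_J|+\sum_{I\ne J}p^\Phi_Ip^\Phi_J)$, and Lemma 3 applies.

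The differences $d=\tilde u-u$ and $\varrho=\tilde q-q_u$ satisfy
$$2(d^2)_t=\big(dd_{xx}-\tfrac12d_x^2+\tfrac32(u+\tilde u)d^2-\tfrac32\varrho^2\big)_x+3(d\varrho)_y+\tfrac32(u+\tilde u)_xd^2 .$$
Hence $I=\iint\operatorname{sech}(y/Y)d^2$ obeys $|I'|\le CI+CY^{-1/2}I^{1/2}$ and $I(0)=0$. Thus $I\le C/Y$. Let $Y\to\infty$. ∎

## 4. Removing the solitons

In this section $t=0$, and $w\in\partial_xC_c^\infty$ is supported in $|y|<L$. Constants may depend on $w$ and $A$.

A smooth function is *negligible at $\pm\infty$* if it and all its derivatives decay faster than every exponential as $x\to\pm\infty$, locally uniformly in $y$. It is *negligible* if this holds at both ends.

If $H_{u_A}f=0$, let $f^s$ be the solution of $H_{u_A+sw}f^s=0$ that equals $f$ for $y\le-L$ and for which $f^s-f$ is negligible. It exists by the Gaussian bounds for parabolic equations, and it is linear in $f$. For solutions of the adjoint equation we impose $f^s=f$ on $y\ge L$ instead.

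**Lemma 9.** *Let $f_1,\dots,f_d$ be a Chebyshev system of solutions of $H_{u_A}f=0$, or of $H^*_{u_A}f=0$. Assume that the $f_i$, their derivatives and $1/\mathrm{Wr}(f)$ grow at most exponentially. Then $\mathrm{Wr}(f^s)=e^{\rho_s}\mathrm{Wr}(f)$, where $\rho_s$ is bounded, negligible, and convex in $s\in\mathbb R$.*

*Proof.* We use the Karlin–McGregor argument [KMcG], and treat the forward equation. On the chamber $x_1<\dots<x_d$, the determinant $Z_s=\det(f_i^s(x_l,y))$ solves
$$\partial_yZ_s=\sum_l\big(\partial_{x_l}^2+(u_A+sw)(x_l,y)\big)Z_s .$$
It vanishes on the walls. At $y=-L$ it is independent of $s$ and has one strict sign.

At each interior point, the Feynman–Kac formula for killed Brownian motion therefore gives $Z_s/Z_0=\int e^{s\xi}d\mu(\xi)$. Here $\mu$ is a probability measure on $|\xi|\le2dL\|w\|_\infty$. So $\log(Z_s/Z_0)$ is convex in $s$, with absolute value at most $2dL\|w\|_\infty|s|$. Let all $x_l\to x$. Negligibility follows from that of $f^s-f$. ∎

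**Proposition 10.** *There exist $v$ with $v,\partial_x^{-1}v_y\in H^\infty$, a frame for $v$, and $B\in\mathrm{Gr}_{\ge0}(k,n)$, such that $u=u_A+w$ satisfies (9) and*
$$\|v\|\le\|w\| .$$

*Proof.* **Step 1: the potential $v$.** The subspaces $A\cap\mathrm{span}(e_j,\dots,e_n)$ and $A+\mathrm{span}(e_1,\dots,e_j)$ form a complete flag through $A$. Each is totally nonnegative: at every step away from $A$, the nonzero minors are minors of the preceding subspace, up to a common factor.

So $\mathrm{span}(e^{\theta_j})$ has a basis $f_1,\dots,f_n$ such that each $\tau_l=\mathrm{Wr}(f_1,\dots,f_l)$ is a positive sum of exponentials, and $f_i=\sum_jA_{ij}e^{\theta_j}$ for $i\le k$.

Let $g_1,\dots,g_k$ be the duals of $f_1,\dots,f_k$. They solve $H^*_{u_A}g=0$, and $\mathrm{Wr}(g_k,\dots,g_{l+1})=\pm\tau_l/\tau_k$. Apply Lemma 9 to each of these systems. Write $\mathrm{Wr}(g^s)=e^{\rho_s}\mathrm{Wr}(g)$ for the full one, and define
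$$v=u+2\partial_x^2\log|\mathrm{Wr}(g^1)|=w+2\partial_x^2\rho_1 .$$
Then $v$ is negligible and vanishes for $y\ge L$.

Let $\tilde f_1,\dots,\tilde f_k$ be the duals of $g^1$, with signs chosen so that $\tilde f_i-f_i$ is negligible. They solve $H_v\tilde f=0$. The Wronskians $\tilde\tau_l=\mathrm{Wr}(\tilde f_1,\dots,\tilde f_l)$ are positive, and $\log(\tilde\tau_l/\tau_l)$ is negligible. Also $\tilde\tau_k=e^{-\rho_1}\tau_k$, so $u=v+2\partial_x^2\log\tilde\tau_k$.

**Step 2: the norm inequality.** Put $F_l=\log(\tilde\tau_l/\tilde\tau_{l-1})$ and $V_l=v+2\partial_x^2\log\tilde\tau_l$, with $\tilde\tau_0=1$. Then $F_{l,y}=F_{l,xx}+F_{l,x}^2+V_{l-1}$, which gives
$$V_l^2-V_{l-1}^2=\big(4F_{l,x}F_{l,y}-\tfrac43F_{l,x}^3\big)_x-2(F_{l,x}^2)_y,$$
$$\sum_{l=1}^kF_{l,x}^2=(\partial_y-\partial_x^2)\log\tilde\tau_k-\sum_{l=0}^{k-1}V_l .$$
Sum the first identity over $l$ and insert the second. Subtract the same formula for $w=0$, and integrate in $x$. Since $\int v\,dx=\int w\,dx=0$, we get
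$$\int(u^2-u_A^2-v^2)\,dx=2\partial_y^2\int\rho_1\,dx .$$
The same holds for $sw$, with $v_s=sw+2\partial_x^2\rho_s$. As $\rho_s=0$ for $y\ge L$,
$$2\int\rho_s(x,-Y)\,dx=\iint(y+Y)_+\,(s^2w^2+2su_Aw-v_s^2).$$
By convexity and $\rho_0=0$, we have $\rho_1+s^{-1}\rho_{-s}\ge0$ for $s>0$. In this combination the terms containing $u_A$ cancel, leaving
$$\iint(y+Y)_+v^2\le(1+s)\iint(y+Y)_+w^2 .$$
Divide by $Y$, let $Y\to\infty$, and then let $s\to0$. Fatou's lemma gives $\|v\|\le\|w\|$.

**Step 3: $n$ solutions of $H_v\psi=0$.** Let $D$ and $\tilde D$ be the Darboux operators of $(f_1,\dots,f_k)$ and $(\tilde f_1,\dots,\tilde f_k)$. Their coefficients differ by negligible functions. Put $b_j=De^{\theta_j}$, so that $H_{u_A}b_j=0$. By variation of constants,
$$\psi_j^\pm=e^{\theta_j}+\sum_{i=1}^k\tilde f_i\int_{\pm\infty}^x\tilde f_i^*\,(b_j^1-\tilde De^{\theta_j})\,dx'$$
solves $\tilde D\psi_j^\pm=b_j^1$, and $\psi_j^\pm-e^{\theta_j}$ is negligible at $\pm\infty$.

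For fixed $y$, no nonzero element of $\ker\tilde D=\mathrm{span}(\tilde f_i)$ is negligible at either end. Both $H_v\psi_j^\pm$ and $\sum_jA_{ij}\psi_j^\pm-\tilde f_i$ lie in this kernel and are negligible at $\pm\infty$. Hence
$$H_v\psi^\pm=0,\qquad A\psi^\pm=\tilde f .$$
The difference $\psi_j^--\psi_j^+$ lies in $\ker\tilde D\cap\ker H_v$, so it is a constant linear combination of the $\tilde f_i$. Thus $\psi^-=\Gamma\psi^+$ for a constant matrix $\Gamma$.

The system $(Df_{k+1},\dots,Df_n)$ has initial Wronskians $\tau_l/\tau_k$. Let $\rho'$ be the function that Lemma 9 assigns to it at $s=1$. Then
$$\mathrm{Wr}(\psi^-)=e^{\rho'-\rho_1}K_{[n]}e^{\theta_{[n]}}. \tag{10}$$
Consequently
$$v+2\partial_x^2\log\mathrm{Wr}(\psi^-)=w+2\rho'_{xx}=0\quad\text{for }y\le-L. \tag{11}$$

**Step 4: the trailing principal minors of $\Gamma$ are positive.** Fix $0\le l<n$ and $\lambda\in(\kappa_l,\kappa_{l+1})$, where $\kappa_0=-\infty$. Let $\Gamma^{(l)}$ be $\Gamma$ with its first $l$ columns replaced by those of the identity matrix.

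On the line $y=L$, the functions $\psi_i^--\sum_j\Gamma^{(l)}_{ij}e^{\theta_j}$ and their $x$-derivatives are $O(e^{\lambda x})$. For $y\geq L$ they solve the free heat equation, so they are $O(e^{\lambda x+\lambda^2y})$ there. On the ray $x=-2\lambda y$, $y\to+\infty$, this is exponentially smaller than every $e^{\theta_j}$. Along that ray, therefore,
$$\frac{\mathrm{Wr}(\psi^-)}{K_{[n]}e^{\theta_{[n]}}}\longrightarrow\det\Gamma^{(l)}=\det(\Gamma_{ij})_{i,j>l}.$$
The limit is positive by (10), because $\rho'-\rho_1$ is bounded.

It follows that $\Gamma=\Gamma_+\Gamma_-$, with $\Gamma_+$ upper unitriangular and $\Gamma_-$ lower triangular with positive diagonal. Define
$$\psi=\Gamma_+^{-1}\psi^-=\Gamma_-\psi^+,\qquad B=A\Gamma_+ .$$
Then $\tilde f=B\psi$. By triangularity, $m_j=e^{-\theta_j}\psi_j$ tends to positive constants as $x\to\pm\infty$, and its derivatives decay exponentially. Both statements are locally uniform in $y$.

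**Step 5: $\psi$ is a frame.** Step 4 controls bounded intervals of $y$, and (H) applies on $y\ge L$.

On $y\le-L$, the duals $\psi_j^*$ solve the free backward heat equation, by (11). With suitable signs, $m_j^*=\pm e^{\theta_j}\psi_j^*$ has positive limits as $x\to\pm\infty$. So the backward form of (H) applies to $m_j^*$.

Up to sign, the $\psi_j$ are the duals of the $\psi_j^*$. Hence $m_j$ is a polynomial in the $m_i^*$ and their derivatives, divided by $e^{\theta_{[n]}}\mathrm{Wr}(\psi^*)$. By (10), this denominator is bounded away from zero. So $m_j\in\mathcal B$ on $y\le -L$.

As $y\to-\infty$, the product $m_jm_j^*$ tends uniformly to a nonzero constant. Thus $|m_j|\ge c$ for $y\ll0$, and the sign is positive because of the limits in $x$. So $\psi$ is a frame.

Since $\rho'=0$ for $y\le -L$, formula (10) now shows that $\rho_1\in\mathcal B$. Hence $v$ and $\partial_x^{-1}v_y=\partial_x^{-1}w_y+2\partial_x\partial_y\rho_1$ lie in $H^\infty$.

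**Step 6: $B$ is totally nonnegative.** Let $c\ne0$ lie in the row space of $B$. Then $\sum c_j\psi_j$ is a combination of the Chebyshev system $\tilde f$, so it has at most $k-1$ zeros on each horizontal line.

At $x=-2\kappa_jy$ with $y\ll0$, the function $\psi_j$ dominates all the other $\psi_i$. If $c_j\ne0$, the sum has the sign of $c_j$ there. Hence $c$ has at most $k-1$ sign changes, and the Gantmacher–Krein theorem applies. Formula (9) follows from the Cauchy–Binet formula. ∎

## 5. Proof of Theorem 2

Equation (1) is invariant under the change of variables $x'=x+ry+\frac34r^2t$, $y'=y+\frac32rt$. So it suffices to treat $r=0$.

### 5.1 Local mass

Let $v$ be a smooth solution with $\|v\|\le N_0$. For $0<\mu\le1$, put $\chi_\mu(s)=\chi(\mu s)$ and $\omega=-\chi_\mu'$. Then $|\omega'|\le\mu\omega$ and $|\omega''|\le\mu^2\omega$. Define
$$F(t,\xi)=\iint\chi_\mu(x-\xi)v^2,\qquad\text{so that}\qquad F_\xi=\iint\omega(x-\xi)v^2 .$$
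The local conservation law is
$$2(v^2)_t=\big(\tfrac12(v^2)_{xx}-\tfrac32(v_x^2+q^2)+2v^3\big)_x+3(vq)_y .$$

Tile the plane by unit squares $Q$. Let $m_Q=\iint_Qv^2$, and let $E_Q$ be the integral of $v^2+v_x^2+q^2$ over the tripled square. Let $\beta$ be a cutoff equal to $1$ on $Q$ and supported in the tripled square.

From $v_y=q_x$ we get $\sup_y\int\beta^2v^2dx\lesssim E_Q$, and hence $\iint(\beta v)^6\lesssim E_Q^3$. Thus
$$\iint_Q|v|^3\lesssim m_Q^{3/4}E_Q^{3/4}\le\epsilon E_Q+C_\epsilon m_Q^3 .$$
With $\omega=\omega(x-\xi)$, it follows that
$$F_t+\tfrac12\iint\omega(v_x^2+q^2)\le\mu^2F_\xi+C_\mu\sum_Qm_Q^2\iint_Q\omega v^2\le\Lambda F_\xi, \tag{12}$$
where $\Lambda=1+C_\mu N_0^4$.

**Lemma 11.** *An $L^2$-bounded sequence of smooth solutions has a subsequence that converges weakly in $L^2$, at every time, to an $L^2$ solution.*

*Proof.* By (12), $v_x$ and $q$ are bounded in $L^2_{\rm loc}(\mathbb R^3)$. Since $v_y=q_x$, interpolation bounds $v$ locally in $L^2_tH^{1/2}$. The equation bounds $v_t$ locally in $L^2_tH^{-4}$. So a subsequence converges strongly in $L^2_{\rm loc}(\mathbb R^3)$, and weakly in $L^2$ for each $t$.

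The limit lies in $X$ locally in time and satisfies $(4v_t-v_{xxx}-3(v^2)_x)_x=3v_{yy}$. Taking the spatial Fourier transform on $\xi\ne0$ gives Duhamel's formula. ∎

### 5.2 A quantitative statement

Fix $c>0$. Choose $\mu\le1$ with $\mu^2\le c/2$, and any $\epsilon>0$ with $4C_\mu\epsilon^2\le c/2$.

**Claim.** *For sufficiently small $\sigma>0$ and all sufficiently large $T$, the following holds. If $v_0\in\partial_xC_c^\infty$, $\|v_0\|\le N_0$ and $\iint_{|z|>\sqrt T}v_0^2\le\sigma$, then $\iint_{x<-4cT}v(T)^2\le2\epsilon$.*

The Claim implies Theorem 2. For each large $T$, approximate the given datum by elements of the dense set $\partial_xC_c^\infty$, and use continuous dependence at time $T$.

To prove the Claim, put $\gamma=\operatorname{sech}(y/T)$ and define a front $x_*(t)$ by
$$x_*'=-2c-K\iint\omega(x-x_*)\gamma v^2,\qquad x_*(0)=-cT .$$
The constant $K$ will be chosen independently of $\sigma$ and $T$.

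**Step 1: $F(t,x_*(t))<\epsilon$ on $[0,T]$.** Initially $F\le\sigma+o(1)$ as $T\to\infty$. Suppose the value $\epsilon$ is first reached at time $t_1$. For $t\le t_1$, each square contained in $\{x\le x_*(t)\}$ has $m_Q\le2\epsilon$. So (12) gives
$$F_t\le cF_\xi+Ce^{-\mu(x_*(t)-\xi)} .$$
Integrate along $\xi(t)=x_*(t_1)-d+c(t_1-t)$, on which $x_*(t)-\xi(t)\ge d+c(t_1-t)$. We obtain
$$F(t_1,x_*(t_1)-d)\le F(0,-cT)+Ce^{-\mu d}\le\epsilon/2$$
for a fixed large $d$. Hence, at time $t_1$,
$$\iint\big(\chi_\mu(x-x_*)-\chi_\mu(x-x_*+d)\big)v^2\ge\epsilon/2. \tag{13}$$

The region $x\ge0$ contributes $o(1)$ to (13). By (12), $F(t,-T-\Lambda t)$ is nonincreasing. Apply this after the changes of variables with $r=\pm1$. It shows that the mass in $\{x<0,\ |y|>(\Lambda+2)T\}$ is at most $4\sigma+o(1)$.

On the remaining region, $\gamma\ge\operatorname{sech}(\Lambda+2)$ and the weight in (13) is at most $de^d\omega(x-x_*)$. Thus $\iint\omega(x-x_*)\gamma v^2\ge c_1$ at time $t_1$, where $c_1>0$ is independent of $K,\sigma,T$.

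Choose $K=\Lambda/c_1$. By (12), $\frac d{dt}F(t,x_*(t))\le-2cF_\xi<0$ at $t_1$. This contradicts the choice of $t_1$.

**Step 2: $x_*(T)\ge-4cT$.** Solve $H_{v_0}\psi=0$ with $\psi=1$ for $y\ll0$. By (H), this is a frame with $n=1$ and $\kappa_1=0$. Evolve it by Lemma 7, and put $a=(\log\psi)_x$ and $h=v+a_x$. The two linear equations for $\psi$ give
$$a_y=(a^2+h)_x,\qquad 4a_t=a_{xxx}+(4a^3+6ah)_x+3h_y .$$
They imply
$$2(a^2)_t=\big(\tfrac12(a^2)_{xx}-\tfrac32(a_x^2+h^2)\big)_x+(3ah+2a^3)_y. \tag{14}$$
The $x$-flux in (14) has no cubic term. This is why no smallness is needed.

Let $G(t)=\iint\chi_\mu(x-x_*)\gamma a^2$. Lemma 5(i) and Hölder's inequality give
$$\iint_{y\in I}(|ah|+|a|^3)\lesssim|I|^{3/4}\quad\text{for intervals with }|I|\ge1. \tag{15}$$
Integrate (14) against $\chi_\mu(x-x_*)\gamma$. Using $x_*'\le-\mu^2/4$, the bound $v^2\le2(a_x^2+h^2)$, and (15), we get
$$\int_0^T\!\!\iint\omega(x-x_*)\gamma v^2\,dt\lesssim G(0)+T^{3/4}. \tag{16}$$

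To bound $G(0)$, use (6) at $t=0$ together with $-2a_xh\le v_0^2/2$. For $y\le-\sqrt T$ this gives $\int a^2dx\le\sigma/2$.

Next take a cutoff $\beta(x)$ equal to $1$ for $x\le-cT/2$ and to $0$ for $x\ge-cT/4$, with $|\beta'|\lesssim1/T$. By (6) and (15), for $y\ge-\sqrt T$,
$$\int\beta a^2dx\le\sigma+CT^{-1}(|y|+\sqrt T)^{3/4}.$$
Since $\chi_\mu(x+cT)\le\beta+e^{-\mu cT/2}$, we find $G(0)\lesssim\sigma T+T^{3/4}$. By (16),
$$x_*(T)\ge-3cT-CK(\sigma T+T^{3/4})\ge-4cT$$
for small $\sigma$ and large $T$. Together with Step 1, this proves the Claim and Theorem 2. ∎

## 6. An estimate at fixed time

From now on, implicit constants depend only on $\kappa$, $N_0$ and a scale $R\ge1$. A bar denotes convolution in $z$ with a fixed nonnegative bump function of integral one, dilated to scale $R$.

**Proposition 12.** *Let $(v,\Phi)$ be a lattice of size $N\le N_0$, let $B\in\mathrm{Gr}_{\ge0}(k,n)$, and define $u$ by (9). Put $\alpha_J=\bar\Phi_J-|J|\bar\Phi_1$, with $R\ge R_0(\kappa,N_0)$, and*
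$$\mathcal E_\pm=\sum_e\sum_{S\subset[n]}\iint\chi(\pm\zeta_e)v_S^2 .$$
*Then $|\alpha_J-\sum_{j\in J}\alpha_j|\lesssim N$, and for either sign*
$$\Big\|u-u_B^\alpha-\sum_Ip_I^\alpha v_I\Big\|^2+\iint u_B^\alpha\Big(|\nabla\alpha_J|^6+\big|\alpha_J-\sum_{j\in J}\alpha_j\big|^6\Big)\lesssim\mathcal E_\pm. \tag{17}$$
*If no three $\kappa_j$ are in arithmetic progression, (17) also holds with every $\alpha_J$ replaced by $\sum_{j\in J}\alpha_j$.*

*Proof.* **Pointwise bounds.** For an increment $\phi$, (L2) gives $|\phi(x,y)-\phi(x',y)|\le N|x-x'|^{1/2}$. To compare heights $y$ and $y+d$, average over an $x$-interval of length $\max(\sqrt d,d)$ and use the formula for $\phi_y$ in (7). This gives
$$|\Phi_J(z)-\Phi_J(z')|\lesssim N\big(|z-z'|^{1/4}+|z-z'|^{1/2}\big). \tag{18}$$
In particular, $\varepsilon_J:=\Phi_J-\bar\Phi_J=O(N)$.

For $E$ as in (L3), both $e^E-1$ and $E_x$ are $O(N)$ in $L^\infty_yL^2_x$. Integrating their product in $x$ gives $e^E-1-E\lesssim N^2$. Hence
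$$|E|\lesssim N,\qquad |E|\asymp|\partial_x(\Phi_{Sj}-\Phi_{Si})|. \tag{19}$$
The function $\Phi_J-\sum_{j\in J}\Phi_j$ is a sum of such terms $E$. This proves the first assertion. Also, (19) shows that $\partial_x(\Phi_I-\Phi_J)=O(N)$ when $|I|=|J|$.

**Bounds along edges.** By (7) and Lemma 5(i), $\nabla\Phi_J$ is $O(N)$ in $L^2+L^3+L^6$. So
$$|\nabla\bar\Phi_J|\le C(\kappa,N_0)NR^{-1/3}. \tag{20}$$
Let $e=(Si,Sj)$ be an edge, and take $R$ large. By (2) and (20), estimate (4) applies with $\zeta=\zeta_e$ to every increment. Estimate (5) applies to every increment of type $l$ with $2\kappa_l\ne\kappa_i+\kappa_j$, in particular to types $i$ and $j$.

For these increments, Poincaré's inequality, (7) and $a^4\le a^2+a^6$ give
$$\iint e^{-|\zeta_e|}\big(|\nabla\phi|^2+|\phi-\bar\phi|^2\big)\lesssim\mathcal E_\pm. \tag{21}$$
Now $[\Phi]_e$ is the difference of two increments, of types $j$ and $i$. Hence
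$$\iint e^{-|\zeta_e|}\big([\Phi_x]_e^2+[\varepsilon]_e^2\big)\lesssim\mathcal E_\pm. \tag{22}$$

**The profile.** Differentiating in (9) gives, almost everywhere,
$$u=\sum_Jp_J^\Phi v_J+\sum_{I,J}p_I^\Phi p_J^\Phi\big(\kappa_I-\kappa_J+\partial_x(\Phi_I-\Phi_J)\big)^2 .$$
We have $p^\alpha=p^{\bar\Phi}$. Along the path $\bar\Phi+s\varepsilon$, $0\le s\le1$, the weights satisfy $\partial_sp_J=\sum_Ip_Ip_J(\varepsilon_J-\varepsilon_I)$, and each $\zeta_e$ changes by $O(1)$. Lemma 3 therefore gives
$$|p^\Phi_J-p_J^\alpha|\lesssim\sum_ee^{-|\zeta_e|}|[\varepsilon]_e| .$$
Applying Lemma 3 also to $G=\Phi_x$, we find
$$\Big|u-u_B^\alpha-\sum_Jp_J^\alpha v_J\Big|\lesssim\sum_ee^{-|\zeta_e|}\Big(|[\Phi_x]_e|+|[\varepsilon]_e|+\sum_J|v_J|\Big).$$
With (22), this bounds the first term in (17).

For the second term, (7) and (19) bound $|\nabla\alpha_J|+|\alpha_J-\sum\alpha_j|$ by a sum of mollifications of $|a|$, $a^2$ and $|h|$, over all increments. These mollifications are bounded. By Jensen's inequality, their sixth powers are at most a constant times mollifications of $a^6+h^2$. Now use $u_B^\alpha\lesssim\sum_ee^{-|\zeta_e|}$ and (4).

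**Additive phases.** Suppose there is no arithmetic progression. Then (21) holds for all increments. Repeat the argument with
$$\varepsilon_J=\Big(\Phi_J-\sum_{j\in J}\Phi_j\Big)+\sum_{j\in J}(\Phi_j-\bar\Phi_j).$$
This is $O(N)$, and it satisfies (22) by (19) and (21). ∎

## 7. Proof of Theorem 1

**Smooth data.** Suppose $w_0\in\partial_xC_c^\infty$ and $\|w_0\|\le N$. Proposition 10 and Lemmas 6–8 give $B$ and lattices $(v(t),\Phi(t))$ of size $N$, such that (9) holds for all $t$. Each $v_J$ is a smooth solution.

Rescale the $\psi_j$, and inversely the columns of $B$, so that $\Phi_j(0,0,0)=0$. Define $\alpha$ as in Proposition 12. By (18) and (19), $|\alpha_J(0,0,0)|\lesssim N$.

For an increment $\phi=\Phi_{Sj}-\Phi_S$, the time equation reads
$$\phi_t=a_{xx}+(\kappa_j+a)(3a_x+\tfrac32v_S)+(\kappa_j+a)^3-\kappa_j^3+\tfrac34\partial_xv_S+\tfrac32\partial_y\partial_x\Phi_S+\tfrac34q .$$
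The term $\frac34q$ cancels in $\Phi_J-|J|\Phi_1$. The other terms are sums of functions, and spatial derivatives of functions, that are $O(N)$ in some $L^p$ with $\frac32\le p\le6$. With (20), this gives
$$|\nabla_{x,y,t}\alpha_J|\le C(\kappa,N_0)NR^{-1/3}.$$
We may assume that $\delta$ is small in terms of $\kappa$. Fix $R\ge R_0$ so that the right side is at most $\delta$ for all $N\le N_0$. Then (a) holds.

**General data.** Take $w_0^m\in\partial_xC_c^\infty$ with $w_0^m\to w_0$ and $\|w_0^m\|\le N$. By Proposition 4, $\|u^m(t)-u(t)\|\to0$ for each $t$. After passing to a subsequence:

* $B^m\to B$ in the compact space $\mathrm{Gr}_{\ge0}(k,n)$;
* $\alpha^m\to\alpha$ locally uniformly, so (a) holds;
* for all $J\subset[n]$ and all $t$, $v_J^m(t)\rightharpoonup v_J(t)$, where $v_J$ is an $L^2$ solution with $\|v_J\|\le N$ (Lemma 11).

Fix $t$, and subtract the constant $|J|\Phi_1^m(0,0,t)$ from $\Phi_J^m(t)$. This preserves the lattice properties, $\alpha^m$ and $u^m$. By (a) and (18), a further subsequence converges locally uniformly to functions $\Phi_J$.

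The second $x$-derivatives are bounded in $L^2$, so the first $x$-derivatives converge strongly in $L^2_{\rm loc}$. Hence (L1)–(L3) and (9) pass to the limit, and $\alpha_J(t)=\bar\Phi_J-|J|\bar\Phi_1$. Proposition 12 therefore applies at every time. Since $\mathcal E_\pm\lesssim N^2$, we obtain (b).

**Asymptotics.** Fix an edge $e$, with $r,c$ as in (2), and fix $M>0$. By (a), for large $t>0$,
$$\{\zeta_e\le M\}\subset\{x+ry+ct<C(\kappa)\delta(|y|+t)\}.$$
Since $c>3r^2/4$ and $\delta$ is small, the right side is a union of two half-planes covered by Theorem 2. Outside it, $\chi(\zeta_e)\le e^{-M}$. Hence $\mathcal E_+\to0$ as $t\to+\infty$. The symmetry $(x,y,t)\mapsto(-x,-y,-t)$ gives $\mathcal E_-\to0$ as $t\to-\infty$.

Now (17) gives (c). It also gives (d), because $u_B^\alpha$ is bounded and $\iint u_B^\alpha v_J^2\lesssim\mathcal E_\pm$. The last assertion of Proposition 12 gives (e) in the same way, after decreasing $\delta$.

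**The cell of $B$.** Assume the hypotheses of (f), and set $t=0$. By (9),
$$w_0-v=2\partial_x^2(\log\tau-\log\tau_A).$$
Let $\ell\to\infty$. By (18), $\ell^{-1}\log\tau(\ell z)$ converges locally uniformly to
$$\Theta_B(z)=\max\{\theta_J(z):\Delta_J(B)>0\},$$
and the same holds for $A$. Also, $\ell(w_0-v)(\ell z)\rightharpoonup0$ in $L^2$. So $\partial_x^2\Theta_A=\partial_x^2\Theta_B$, and the two functions have their corners on the same rays.

These rays are the directions of the unbounded line solitons. Consider an irreducible positroid cell with derangement $\pi$. By [KW1, KW2], its rays are $x+(\kappa_i+\kappa_{\pi(i)})y=0$, with $y>0$ if $\pi(i)>i$ and $y<0$ if $\pi(i)<i$. Since pair sums are distinct, there are $n$ rays, and they determine $\pi$.

A reducible point has the rays of an irreducible point on fewer indices, so it has fewer than $n$ rays. Thus $B$ is irreducible, has the same derangement as $A$, and lies in the same cell.

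**The distance from $A$ to $B$.** Let $Q$ be the unit square centred at the origin. By (a) and (b), $\|u_A(0)-u_B(0)\|_{L^2(Q)}\lesssim N$. Consider the smooth map $B\mapsto u_B(0)|_Q$, in Plücker coordinates normalized to have sum one.

Suppose a point $B'\in\mathrm{Gr}_{\ge0}(k,n)$ has the same image as $A$. By analyticity and the preceding argument, it lies in the cell of $A$. On $y=0$ we have $\tau_{B'}=e^{\lambda x+\lambda'}\tau_A$, and $\lambda=0$ because the exponents agree. The $\kappa_J$ are distinct, so $B'=A$.

The differential at $A$ is injective. Indeed, if it kills a variation $\dot\tau$, then $\dot\tau/\tau_A$ is affine in $x$ on $y=0$. It is also bounded, hence constant, so the normalized Plücker variation is zero.

By compactness, $\operatorname{dist}(A,B)\le C_A\|u_A(0)-u_B(0)\|_{L^2(Q)}$. This proves (f) and completes the proof. ∎
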